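\documentclass[10pt, a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}

\title{The exact order of the error probability in repeated social learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ Bayesian agents on a strongly connected network who receive a private signal about a binary state in every period and see the past actions of their neighbors. We prove that the probability of a mistake at time $t$ is of exact order $t^{-\kappa}e^{-\rho t}$, with explicit exponents that depend neither on the network nor on the equilibrium. For Gaussian signals, $\kappa=3\sqrt n/2$. The result holds for myopic agents, and for arbitrarily patient agents if the signals are unbounded or the network is complete. We also show that no strategy profile has an error of smaller order, and that a late unanimous mistake typically goes back to the first few periods.
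\end{abstract}

\section{Introduction}
\subsection{General introduction}

Let $\theta\in\{+,-\}$ be an unknown state and let $n\ge2$. At each time $t=1,2,\ldots$, agent $i\in\{1,\ldots,n\}$ receives a private signal $\xi^i_t$. Under the measure $\P_\theta$, all signals are i.i.d.\ with law $\mu_\theta$, where $\mu_+\ne\mu_-$ are mutually absolutely continuous. We set $X:=\log(d\mu_+/d\mu_-)$, $X^i_t:=X(\xi^i_t)$ and $S^i_t:=X^i_1+\cdots+X^i_t$. Throughout, we assume that
\[
\Lambda(\lambda):=\log\E_-[e^{\lambda X}]
\]
is finite in a neighborhood of $[0,1]$. This function is strictly convex and vanishes at $0$ and $1$. A single agent guesses the state by the sign of her random walk $S^i_t$. By \cite{BR}, she is wrong with a probability of order
\begin{equation}\label{eq:classic}
t^{-1/2}e^{t\min\Lambda}.
\end{equation}
Agents who pool their signals obtain \eqref{eq:classic} with $nt$ in place of $t$.

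The problem changes when the agents see only each other's guesses, because the meaning of a guess depends on all earlier ones. The question of how fast rational agents learn from actions was raised in \cite{GK}. For repeated signals, it was taken up by Harel, Mossel, Strack and Tamuz \cite{HMST}, who study myopic agents that all observe one another. They estimate the probability of \emph{rational groupthink}, the event that all agents keep choosing the wrong action. They deduce that the exponential rate of learning stays bounded as $n\to\infty$. Huang, Strack and Tamuz \cite{HST} ask for the equilibrium speed of learning and for its dependence on the network and on the discount factor, and they prove an upper bound that is uniform in both. Brandl \cite{Brandl} gives an upper bound for arbitrary strategies. Recently, Liu \cite{Liu} determined the exact exponential rate for symmetric binary signals on the complete network, in every equilibrium, and showed that no other network improves on it for all agents. See also \cite{Ros} for a comparison of myopic groups with a single agent.

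These results concern the exponential rate. Our aim is the full counterpart of \eqref{eq:classic}, that is, the error probability up to constant factors, for general signals and networks. As far as we know, this has not been obtained before even for two myopic agents. The polynomial factor turns out to differ from the one in \eqref{eq:classic}, and its exponent depends on the size of the group. It comes from a persistence problem for $n$ random walks, each of which is absorbed at a boundary determined by the survival probabilities of the others.

The model is the following. Agent $i$ observes a set $\mathcal N_i\ni i$ of agents. The network is \emph{strongly connected} if every agent can be reached from every other one along a chain of observations. It is \emph{complete} if everybody observes everybody. A strategy profile specifies each action $a^i_t\in\{+,-\}$ as a measurable function of
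\[
\xi^i_1,\ldots,\xi^i_t\quad\text{and}\quad(a^j_s\colon j\in\mathcal N_i,\ s<t).
\]
We write $\mathcal F^i_t$ for the $\sigma$-field generated by these variables. Mixed strategies are included, since an independent uniform variable may be attached to each signal. The quantity of interest is
\[
e_t:=\P_-(a^i_t=+\text{ for some }i)+\P_+(a^i_t=-\text{ for some }i).
\]

The next subsection contains our results, and Section~\ref{sec:examples} applies them to equilibria and to specific signals. In Section~\ref{sec:aux}, we fix notation (Subsection~\ref{sub:notation}), estimate a single random walk (Subsection~\ref{sub:rw}) and then turn to the interacting agents (Subsection~\ref{sub:model}). The theorems are proved in Section~\ref{sec:proofs}.

\subsection{Main results}

We first define the exponents. Let
\begin{equation}\label{eq:rho}
\rho_-:=\max_{0\le\lambda\le1}\frac{-n\Lambda(\lambda)}{1+(n-1)\lambda},\qquad
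\rho_+:=\max_{0\le\lambda\le1}\frac{-n\Lambda(1-\lambda)}{1+(n-1)\lambda}.
\end{equation}
By strict convexity, the maxima are attained at unique points $\lambda_-,\lambda_+\in(0,1)$. We set
\[
\kappa_\pm:=\frac32\cdot\frac{n}{1+(n-1)\lambda_\pm},\qquad
f_\pm(t):=(1+t)^{-\kappa_\pm}e^{-\rho_\pm t},\qquad f:=\max(f_-,f_+).
\]
For large $t$, we have $f(t)=(1+t)^{-\kappa}e^{-\rho t}$, where $\rho:=\min(\rho_-,\rho_+)$ and $\kappa$ is one of $\kappa_\pm$. The number $\rho$ is the groupthink rate, which goes back to \cite{HMST}. Strict convexity also gives $\rho_-<-\Lambda'(0)$ and $\rho_+<\Lambda'(1)$, so that
\begin{equation}\label{eq:KL}
\E_-[X]<-\rho<0<\rho<\E_+[X].
\end{equation}

We use two assumptions. Let $Z^i_t$ be the logarithm of the density of $\P_+$ with respect to $\P_-$ on $\mathcal F^i_t$. The first assumption says that an agent follows her belief when it is strong enough: there are real numbers $d_-\le d_+$ such that, almost surely, for all $i$ and $t$,
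\begin{equation}\label{C1}
a^i_t=+\ \text{ if }Z^i_t>d_+,\qquad a^i_t=-\ \text{ if }Z^i_t<d_-.
\tag{C1}
\end{equation}
Between the two levels, the behavior is arbitrary. The second assumption is that the network is complete or
\begin{equation}\label{C2}
\mu_+(X>\rho+d_+-d_-)>0\quad\text{and}\quad\mu_+(-X>\rho+d_+-d_-)>0.
\tag{C2}
\end{equation}
We will see in Section~\ref{sec:examples} that \eqref{C1} holds for myopic agents and in every Nash equilibrium with discounting. Condition \eqref{C2} always holds for myopic agents. It holds for every discount factor if $X$ is unbounded in both directions.

Our first result gives the order of the error probability.

\begin{thm}\label{thm:order}
Let the network be strongly connected and assume \eqref{C1}. Assume further that the network is complete or that \eqref{C2} holds. Then there are constants $c,C\in(0,\infty)$ such that, for all large $t$,
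\begin{equation}\label{eq:main}
cf(t)\le\P_-(a^i_t=+\text{ for all }i)+\P_+(a^i_t=-\text{ for all }i)\le e_t\le Cf(t).
\end{equation}
\end{thm}

In particular, each single agent errs with a probability of order $t^{-\kappa}e^{-\rho t}$. The time she needs to bring this probability below $\varepsilon$ is
\[
\frac1\rho\log\frac1\varepsilon-\frac\kappa\rho\log\log\frac1\varepsilon+O(1),\quad\text{as }\varepsilon\to0.
\]
The network, the prior, the discount factor and the choice of equilibrium affect only the bounded term. We do not claim that $e_t/f(t)$ converges. The upper bound is also left open for incomplete networks when \eqref{C2} fails.

The second result shows that agents who coordinate on arbitrary rules cannot reach a smaller order.

\begin{thm}\label{thm:optimal}
Consider any network and any strategy profile. If $e_t=O(f(t))$, then the first inequality in \eqref{eq:main} holds for some $c>0$ and all large $t$. In particular, no profile satisfies $e_t=o(f(t))$.
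\end{thm}

By \eqref{eq:main}, unanimous mistakes account for a fraction of $e_t$ that is bounded away from zero. The third result describes them. After renaming the states, we may assume that $f=O(f_-)$. Let $T_t$ be the last time $s\le t$ at which some agent plays $-$, with $T_t:=0$ if there is none.

\begin{thm}\label{thm:conditioned}
Under the assumptions of Theorem~\ref{thm:order}, let $f=O(f_-)$ and set $\P^*_t:=\P_-(\,\cdot\mid a^i_{t+1}=+\text{ for all }i)$. Then there are $c,C\in(0,\infty)$ such that, for all large $t$, all agents $j$ and all $z\ge0$,
\[
\P^*_t(T_t>z)\le Ce^{-cz}\quad\text{and}\quad
\P^*_t\Big(\Big|S^j_t+\frac{n-1}{n}\big(\rho t+\kappa\log(1+t)\big)\Big|>z\Big)\le Ce^{-cz}.
\]
\end{thm}

Thus the wrong consensus is formed within a time of order one. Moreover, every agent holds strong private evidence against it, and the amount of this evidence is deterministic up to an error of order one.

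The value of $\kappa$ can be guessed as follows. Suppose that each agent keeps playing $+$ while her walk stays above $-qs-\beta\log s$, where $q=(n-1)\rho_-/n$. In state $+$, she first falls below this curve at time $t$ with a probability of order $t^{-3/2-(1-\lambda_-)\beta}e^{-\rho_-t}$. In state $-$, all walks stay above it with a probability of order $t^{-n(3/2-\lambda_-\beta)}e^{-\rho_-t}$. An agent on the curve is indifferent, so the two orders must agree. This determines $\beta$ and gives $\kappa_-$. The factor $3/2$ has the same origin as in Bramson's correction for branching Brownian motion \cite{Bramson}.

The true boundaries depend on the agent and on what she has seen, and we do not compute them. Instead, we show that a bound on $e_t$ improves itself. If $e_s\le Mf(s)$ for $s\le t$, then the boundaries cannot lie more than about $\log M$ below the above curve. Consequently, the probability that all agents err is at most $C(\log M)^{4n}f(t)$. All other mistakes contribute $o(M)f(t)$, so $M$ must stay bounded.

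To sum over the possible histories, we split at the last change of sign, charge a summable penalty for the changes and apply a persistence estimate to the final stretch. This technique is used for random walks with absorption in \cite{Vys} and \cite{Buck}. There the penalty comes from the absorption rule. Here it has to be derived from the reactions of the other agents.

\section{Examples}\label{sec:examples}

Let $\theta=+$ have prior probability $p_0\in(0,1)$. In each period, an agent earns an unobserved payoff, which is $1$ if her action equals $\theta$ and $0$ otherwise. Her posterior log-odds are $Z^i_t-d_0$, where $d_0:=\log((1-p_0)/p_0)$. We first check our assumptions for the two standard kinds of agents.

\begin{itemize}
\item \emph{Myopic agents:}\\
Each agent plays a most likely state, with any rule for ties. Then \eqref{C1} holds with $d_-=d_+=d_0$, and \eqref{C2} follows from \eqref{eq:KL}. Hence our theorems apply on every strongly connected network.

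\item \emph{Patient agents:}\\
Payoffs are discounted by a factor $\delta\in(0,1)$, and the profile is a Nash equilibrium. It was observed in \cite{HST} that confident agents then act myopically. Indeed, suppose that an agent plays a state of posterior probability $\varepsilon$. Her expected payoff from then on is at most $\varepsilon+\delta/(1-\delta)$. Playing the other state forever yields $(1-\varepsilon)/(1-\delta)$, which is strictly more if $(1-\varepsilon)/\varepsilon>1/(1-\delta)$. Thus \eqref{C1} holds with
\[
d_\pm=d_0\pm\log\frac1{1-\delta}.
\]
Our theorems apply for every $\delta$ if the network is complete or $X$ is unbounded in both directions. In the remaining cases, they apply for all small $\delta$.
\end{itemize}

Next, we look at the two most common signal distributions.

\begin{itemize}
\item \emph{Gaussian signals:}\\
Let $\mu_\pm$ be normal with mean $\pm1$ and variance $\sigma^2$. Then $\Lambda(\lambda)=-2\lambda(1-\lambda)/\sigma^2$ and $\lambda_\pm=1/(1+\sqrt n)$. On every strongly connected network, for every discount factor and in every equilibrium, $e_t$ is of order
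\[
t^{-3\sqrt n/2}\exp\Big(-\frac{2n}{(1+\sqrt n)^2}\cdot\frac t{\sigma^2}\Big).
\]
As $n\to\infty$, the rate $\rho$ increases to four times the rate of a single agent, in line with the bound in \cite{HMST}. The polynomial exponent grows without bound.

\item \emph{Binary signals:}\\
Let each signal equal the state with probability $p\in(1/2,1)$. Then
\[
\Lambda(\lambda)=\log\big(p^\lambda(1-p)^{1-\lambda}+p^{1-\lambda}(1-p)^\lambda\big).
\]
On the complete network, Theorem~\ref{thm:order} covers every equilibrium and refines the exponential rate of \cite{Liu} to an estimate up to constants. On the other strongly connected networks, it applies if $(1-\delta)^2p>(1-p)e^\rho$.
\end{itemize}

\section{Auxiliary results}\label{sec:aux}

\subsection{Notation}\label{sub:notation}

In this section, $c$ and $C$ are positive constants that depend only on $n$, $\mu_\pm$ and $d_\pm$. Their values may differ between occurrences. Inclusions of events are meant up to null sets. We omit the index of an agent when only one signal sequence is involved.

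Exchanging the two states replaces $X$ by $-X$, $\Lambda(\lambda)$ by $\Lambda(1-\lambda)$ and $d_\pm$ by $-d_\mp$. This preserves our assumptions, so every statement below has a mirror version.

\paragraph{Change of measure.}
From now on, $\lambda:=\lambda_-$, $q:=(n-1)\rho_-/n$ and $\beta:=(n-1)\kappa_-/n$. The definitions and the first-order condition in \eqref{eq:rho} give
\[
\Lambda'(\lambda)=-q,\qquad-\Lambda(\lambda)=\lambda q+\rho_-/n,\qquad\kappa_-/n+\lambda\beta=3/2.
\]
Under $\Q$, let the signals of one agent be i.i.d.\ with law $e^{\lambda X-\Lambda(\lambda)}\mu_-$. We set
\[
W_t:=S_t+qt,\qquad Y_t:=W_t+\beta\log(1+t).
\]
Under $\Q$, the walk $W$ is centered and non-degenerate, and it has all moments. On the $\sigma$-field of the first $t$ signals,
\begin{align}
\frac{d\P_-}{d\Q}&=e^{-\lambda W_t-\rho_-t/n}=e^{-\lambda Y_t}(1+t)^{3/2}f_-(t)^{1/n},\label{eq:minus}\\
\frac{d\P_+}{d\Q}&=e^{(1-\lambda)W_t-\rho_-t}=e^{(1-\lambda)Y_t}(1+t)^{3/2}f_-(t).\label{eq:plus}
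\end{align}
Let $\Q^j$ be the product measure under which the signals of agent $j$ follow $\Q$ and all other signals have law $\mu_+$. Let $\mathcal H^j_s$ be generated by the first $s$ signals of $j$ and by all signals of the other agents. Since $\E_+[e^{-S_s}]=1$, H\"older's inequality yields
\begin{equation}\label{eq:holder}
\Q^j(E)=\E_+\big[e^{-(1-\lambda)S^j_s-\Lambda(\lambda)s};E\big]\le e^{|\Lambda(\lambda)|s}\,\P_+(E)^\lambda,\quad E\in\mathcal H^j_s.
\end{equation}

\paragraph{Histories and views.}
The \emph{history} is $H_t:=(a^i_s\colon i\le n,\ s\le t)$, and the \emph{view} of agent $j$ is $V^j_t:=(a^i_s\colon i\in\mathcal N_j,\ s\le t)$. For a fixed history $h$ or view $v$ of length $t$, we write $h|_s$ and $v|_s$ for the first $s$ periods.

Feed the strategy of agent $i$ with her own signals and with the past actions recorded in $h$. Let $\tau^i(h)$ be the first time $s\le t$ at which the result differs from $h^i_s$, and let $\tau^i(h):=\infty$ if there is no such time. This is a stopping time for the signals of $i$ alone, which we regard as the absorption time of her walk. Induction on $s$ gives the standard product formula
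\begin{equation}\label{eq:product}
\{H_s=h|_s\}=\bigcap_i\{\tau^i(h)>s\},\quad s\le t.
\end{equation}
The time $\tau^j(h)$ depends on $h$ only through the view $v$ of $j$, and we also denote it by $\tau^j(v)$. Hence
\begin{equation}\label{eq:view}
\{V^j_s=v|_s\}=\{\tau^j(v)>s\}\cap O_s(v),\qquad O_s(v):=\bigcup_h\bigcap_{i\ne j}\{\tau^i(h)>s\},
\end{equation}
where $h$ runs over the histories of length $s$ that agree with $v|_s$. The events $O_s(v)$ decrease in $s$ and do not involve the signals of $j$. We only consider views of positive probability, and we set
\[
\pi^\pm_s(v):=\P_\pm(O_s(v)),\qquad b_s(v):=\log\big(\pi^-_{s-1}(v)/\pi^+_{s-1}(v)\big).
\]
By \eqref{eq:view}, we have $Z^j_s=S^j_s-b_s(v)$ on $\{V^j_{s-1}=v|_{s-1}\}$.

\paragraph{Consequences of \eqref{C1}.}
Assume \eqref{C1} and let $D:=\max(|d_-|,|d_+|)$. If $v^j_s=+$, then $\tau=\tau^j(v)$ satisfies
\begin{equation}\label{eq:threshold}
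\{\tau>s-1,\ S^j_s>b_s(v)+d_+\}\subseteq\{\tau>s\}\subseteq\{S^j_s\ge b_s(v)+d_-\}.
\end{equation}
Further, $Z^j_s\ge-D$ whenever $a^j_s=+$, and therefore
\begin{equation}\label{eq:bayes}
\P_-(a^j_s=+,\ B)\le e^D\,\P_+(a^j_s=+,\ B),\quad B\in\mathcal F^j_s.
\end{equation}
The mirror version gives $\P_+(a^j_s=-)\le\P_+(S_s\le0)+e^D\P_-(S_s>0)\le Ce^{\Lambda(1/2)s}$. Thus
\begin{equation}\label{eq:apriori}
\P_+(\text{some agent plays $-$ after time }s)\le Ce^{-cs}.
\end{equation}
Finally, let $U_t$ be the event that every agent plays $+$ at least once after time $t$. Let $\mathcal G^j_t\subseteq\mathcal F^j_{t+1}$ be generated by $V^j_t$ and the first $t$ signals of $j$. We split at the first time after $t$ at which $j$ plays $+$ and apply \eqref{eq:bayes}. This gives
\begin{equation}\label{eq:transfer}
\P_-(U_t\cap B)\le e^D\,\P_+(B),\quad B\in\mathcal G^j_t.
\end{equation}

\subsection{Auxiliary results for random walks}\label{sub:rw}

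We need four known estimates for a centered random walk $W$ with finite positive variance; see (A.1), (A.3), Lemma~A.1 and Lemma~A.3 in the arXiv version of \cite{AS}. For $m\ge0$ and $y\ge0$,
\begin{align}
\sup_{x\in\R}\Q(x\le W_m\le x+y)&\le C(1+y)(1+m)^{-1/2},\label{eq:rw1}\\
\Q(W_r\ge-y\text{ for }r\le m)&\le C(1+y)(1+m)^{-1/2},\label{eq:rw2}\\
\Q(W_r\ge0\text{ for }r\le m,\ W_m\le y)&\le C(1+y)^2(1+m)^{-3/2}.\label{eq:rw3}
\end{align}
Moreover, there is $C_0$ such that, for every sequence $0\le y_m=O(m^{1/2})$,
\begin{equation}\label{eq:rw4}
\liminf_{m\to\infty}m^{3/2}\,\Q\Big(\min_{r\le m}W_r\ge0,\ \min_{m<r\le2m}W_r\ge y_m,\ W_{2m}\le y_m+C_0\Big)>0.
\end{equation}
They also apply to a reversed walk $(W_{t-r}-W_t)_{r\le t}$. We first transfer them to the process $Y$, using the three-part argument of \cite{AS}.

\begin{lem}\label{lem:ballot}
\begin{enumerate}
\item[(a)] For $0\le s\le t$, $K\ge0$ and $x,y\ge-K$,
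\[
\Q\Big(\min_{s\le r\le t}Y_r\ge-K,\ Y_t\le y\ \Big|\ Y_s=x\Big)\le C\,\frac{(1+x+K)^2(1+y+K)^2}{(1+t-s)^{3/2}}.
\]
\item[(b)] There is $K_0$ such that, for all large even $t$,
\[
\Q\Big(\min_{r\le t}Y_r\ge-K_0,\ Y_t\le0\Big)\ge c(1+t)^{-3/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) By translation, we may take $K=0$. Split a path of length $m$ at a time $r$ where it attains its minimum. Apply \eqref{eq:rw3} to the reversed first part and \eqref{eq:rw2} to the second part. This gives
\begin{align*}
\Q(W_r\ge-x-\beta\log(1+r)\text{ for }r\le m)
&\le C\sum_{r=0}^m\frac{(1+x+\beta\log(1+r))^2}{(1+r)^{3/2}(1+m-r)^{1/2}}\\
&\le C(1+x)^2(1+m)^{-1/2}.
\end{align*}
Now let $m:=\lfloor(t-s)/3\rfloor$. On the event in (a), the first $m$ steps after time $s$ satisfy the condition just estimated, because $1+s+r\le(1+s)(1+r)$. The last $m$ steps satisfy $W_{t-r}-W_t\ge Y_{t-r}-Y_t\ge-y$ for $r\le m$, which we estimate by \eqref{eq:rw2}. Given these two groups of steps, the sum of the remaining ones must lie in an interval of length $y$, which we estimate by \eqref{eq:rw1}. The product of the three bounds gives the claim.

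(b) Let $t=2m$ and apply \eqref{eq:rw4} to the reversed walk, with $y_m=\beta\log(1+t)$. On the resulting event, $W_r\ge-C_0$ for $r<m$, $W_r\ge-y_m-C_0$ for $m\le r\le t$, and $W_t\le-y_m$. So we can take $K_0:=C_0+\beta\log2$.
\end{proof}

The next lemma holds for an arbitrary absorption rule. If absorption is rare in state $+$, then survival cannot be too rare in state $-$.

\begin{lem}\label{lem:absorption}
Let $\tau$ be a stopping time for the signals of one agent and let $k\ge1$ be an integer. Assume that
\[
\P_+(\tau=\infty)\ge e^{-k}\quad\text{and}\quad\P_+(\tau=s)\le e^kf_-(s)\ \text{ for all }s>k.
\]
Then $\P_-(\tau>t)\ge e^{-Ck}f_-(t)^{1/n}$ for all $t\ge0$.
\end{lem}

\begin{proof}
Let $s_0:=C_1k$, where the positive integer $C_1$ is fixed below. Since $X$ has an exponential moment under $\P_+$, there is $C_2$, depending on $C_1$, such that $E:=\{\tau>s_0,\ S_{s_0}\le C_2k\}$ satisfies $\P_+(E)\ge e^{-k}/2$.

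Under $\P'$ and $\Q'$, let the first $s_0$ signals have law $\mu_+$, and let the later ones follow $\P_-$ and $\Q$, respectively. Let $Y'$ be the process $Y$ built from the signals after time $s_0$. For a large even $t$, set
\[
B:=\Big\{\min_{r\le t}Y'_r\ge-K_0,\ Y'_t\le0\Big\}.
\]
By independence, \eqref{eq:minus} and Lemma~\ref{lem:ballot}(b),
\begin{equation}\label{eq:mainterm}
\P'(E\cap B)\ge ce^{-k}f_-(t)^{1/n}.
\end{equation}
We now remove the paths that are absorbed on the way. Let $1\le r\le t$. We use \eqref{eq:minus}, Lemma~\ref{lem:ballot}(a) at time $r$, and the bound $(1+x+K_0)^2\le Ce^{(1-\lambda)x}$ for $x\ge-K_0$. Together with \eqref{eq:plus}, they give
\begin{align*}
\P'(\tau=s_0+r,\ B)
&\le C\,\frac{(1+t)^{3/2}f_-(t)^{1/n}}{(1+t-r)^{3/2}}\ \E_{\Q'}\big[e^{(1-\lambda)Y'_r};\tau=s_0+r\big]\\
&=C\,\frac{(1+t)^{3/2}f_-(t)^{1/n}}{(1+t-r)^{3/2}(1+r)^{3/2}}\cdot\frac{\P_+(\tau=s_0+r)}{f_-(r)}.
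\end{align*}
The last fraction is at most $e^{k-\rho_-s_0}$. Hence the sum over $r$ is at most $Ce^{k-\rho_-s_0}f_-(t)^{1/n}$, where $C$ does not depend on $C_1$. We fix $C_1$ so large that this is at most half of the right-hand side of \eqref{eq:mainterm} for every $k\ge1$. On $E$, we have $d\P_-/d\P'=e^{-S_{s_0}}\ge e^{-C_2k}$. Therefore
\[
\P_-(\tau>t)\ge e^{-C_2k}\,\P'(E\cap B,\ \tau>s_0+t)\ge e^{-Ck}f_-(t)^{1/n}.
\]
The remaining values of $t$ follow from the monotonicity of the left-hand side.
\end{proof}

\subsection{Auxiliary results for the learning model}\label{sub:model}

For a fixed time $t$ and a number $M\ge2$, we will study the consequences of the bound
\begin{equation}\label{eq:M}
e_s\le Mf_-(s)\quad\text{for all }s\le t.
\end{equation}
The first lemma holds for every network and every strategy profile.

\begin{lem}\label{lem:history}
Assume \eqref{eq:M} and let $k\ge1$ be an integer. Let $h$ be a history of length $t$ that contains no $-$ after time $k$ and satisfies $\P_+(H_t=h)\ge e^{-k}$. Then, for all agents $i$ and all $s\le t$,
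\[
\P_-(\tau^i(h)>s)\ge(Me^k)^{-C}f_-(s)^{1/n}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:product}, we have $\P_+(\tau^i(h)=\infty)\ge e^{-k}$ and, for $k<s\le t$,
\begin{align*}
e^{-k}\,\P_+(\tau^i(h)=s)&\le\P_+(\tau^i(h)=s)\prod_{j\ne i}\P_+(\tau^j(h)>s-1)\\
&=\P_+(H_{s-1}=h|_{s-1},\ a^i_s=-)\le Mf_-(s).
\end{align*}
The time $\tau^i(h)$ takes no finite value above $t$. So Lemma~\ref{lem:absorption} applies with $k+\lceil\log M\rceil$ in place of $k$.
\end{proof}

For the rest of this subsection, the network is strongly connected and \eqref{C1} holds. We fix
\[
L:=n\log2+(2|\Lambda(\lambda)|+1)/\lambda.
\]
For an integer $k\ge1$, call a view $v$ of agent $j$ of length $t$ \emph{$k$-regular} if it contains no $-$ after time $k$ and $\P_+(V^j_t=v)\ge e^{-Lk}$. An agent with a regular view cannot have been far below the critical curve.

\begin{lem}\label{lem:barrier}
There is $C_3\ge1$ with the following property. Assume \eqref{eq:M} and set $K:=C_3(k+\log M)$. If $V^j_t$ is $k$-regular, then $Y^j_s\ge-K$ for $k<s\le t$.
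\end{lem}

\begin{proof}
Let $v$ be $k$-regular. By \eqref{eq:apriori}, there is an integer $k_1\in[k,Ck]$ such that a $-$ occurs after time $k_1$ with $\P_+$-probability at most $e^{-Lk}/2$. At most $2^{nk_1}$ histories of length $t$ contain no $-$ after time $k_1$. So one of them, say $h$, agrees with $v$ and satisfies $\P_+(H_t=h)\ge2^{-nk_1-1}e^{-Lk}$. We apply Lemma~\ref{lem:history} to $h$, with a constant multiple of $k$ in place of $k$. Since $\pi^+_{s-1}(v)\le1$, we get
\[
b_s(v)\ge\sum_{i\ne j}\log\P_-(\tau^i(h)>s)\ge-C(k+\log M)-qs-\beta\log(1+s).
\]
The claim follows from the second inclusion in \eqref{eq:threshold}.
\end{proof}

The next lemma provides the penalty for views that become regular only late. Let $B^j_k$ be the event that $V^j_t$ contains no $-$ after time $k$ and takes a value $v$ with $\P_+(V^j_t=v)<e^{-L(k-1)}$.

\begin{lem}\label{lem:penalty}
Assume that $\rho_-=\rho$.
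\begin{enumerate}
\item[(a)] For $i\ne j$ and $s\ge1$, we have $\Q^j(a^i_s=-)\le Ce^{-cs}$.
\item[(b)] For $k,t\ge1$, there is $E\in\mathcal H^j_{2k}$ with $B^j_k\subseteq E$ and $\Q^j(E)\le Ce^{-ck^{1/3}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{eq:KL}, there is $\varepsilon>0$ with $\alpha:=\rho+2\varepsilon<\E_+[X]$. The mirror version of \eqref{eq:bayes} gives
\[
\P_+(a^i_s=-,\ S^i_s\ge\alpha s)\le e^D\,\P_-(S_s\ge\alpha s)\le e^{D-\alpha s}.
\]
By \eqref{eq:plus}, the density of $\Q^j$ with respect to $\P_+$ on $\mathcal H^j_s$ is at most $e^{(\rho+\varepsilon)s}$ when $W^j_s\ge-\varepsilon s$. Since $i\ne j$, it follows that
\[
\Q^j(a^i_s=-)\le\P_+(S_s<\alpha s)+\Q(W_s<-\varepsilon s)+e^{D-\varepsilon s}.
\]
The first two terms decay exponentially by Chernoff's bound.

(b) By \eqref{eq:holder} and the choice of $L$,
\begin{equation}\label{eq:small}
E\in\mathcal H^j_{2k}\ \text{ and }\ \P_+(E)\le C2^{nk}e^{-Lk}\quad\text{imply}\quad\Q^j(E)\le Ce^{-k}.
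\end{equation}
Each view $v$ that contributes to $B^j_k$ is determined by its first $k$ periods, so there are at most $2^{nk}$ of them. If $t<2k$, we can apply \eqref{eq:small} to $E=B^j_k$. Let now $t\ge2k$. We divide these views into two classes.

The first class consists of the views with $\pi^+_t(v)<e^{-k^{1/3}}\pi^+_k(v)$. They are covered by the event $E_1:=\bigcup_v(\{\tau^j(v)>k\}\cap O_t(v))$, where $v$ runs over this class. By \eqref{eq:view},
\[
\Q^j(E_1)\le e^{-k^{1/3}}\sum_v\Q^j(V^j_k=v|_k)\le e^{-k^{1/3}}.
\]

For a view $v$ in the second class, the monotonicity of $\pi^\pm_s(v)$ gives
\begin{equation}\label{eq:rise}
b_r(v)\le b_s(v)+k^{1/3},\quad k<s\le r\le t.
\end{equation}
Set $w:=D+k^{1/3}$, and let $\nu$ be the first time $s\in(k,2k]$ with $S^j_s>b_s(v)+w$, or $\infty$ if there is none. By \eqref{eq:threshold}, the event $\{V^j_t=v,\ \nu=\infty\}$ is contained in
\[
\{V^j_k=v|_k\}\cap\{|S^j_s-b_s(v)|\le w\text{ for }k<s\le2k\}.
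\]
Let $E_2$ be the union of these events over the second class. By \eqref{eq:rw1}, a sum of $\lceil Cw^2\rceil$ steps falls into a given interval of length $2w$ with probability at most $1/2$. Cutting $(k,2k]$ into blocks of this length yields $\Q^j(E_2)\le Ce^{-ck^{1/3}}$.

It remains to treat $\nu\le2k$. Let $F(v):=\{\nu\le2k,\ \tau^j(v)>\nu\}$. If $F(v)$ occurs and $S^j_r\ge S^j_\nu$ for all $r\ge\nu$, then $\tau^j(v)>t$ by \eqref{eq:rise} and \eqref{eq:threshold}. Under $\P_+$, the walk has positive drift, so it never falls below its starting point with positive probability. The strong Markov property gives $\P_+(F(v))\le C\,\P_+(\tau^j(v)>t)$, and hence
\[
\P_+(F(v)\cap O_t(v))\le C\,\P_+(V^j_t=v)\le Ce^{-Lk}.
\]
So \eqref{eq:small} applies to the union $E_3$ of the events $F(v)\cap O_t(v)$ over the second class. The event $E:=E_1\cup E_2\cup E_3$ has the required properties.
\end{proof}

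We can now estimate the probability that all agents err. Let $N$ be the smallest $k\ge1$ for which all views $V^1_t,\ldots,V^n_t$ are $k$-regular. It is almost surely finite. We set $\Gamma_k:=U_t\cap\{N=k\}$.

\begin{lem}\label{lem:core}
Assume $\rho_-=\rho$ and \eqref{eq:M}. Let $k\ge1$, and let $K$ be as in Lemma~\ref{lem:barrier}.
\begin{enumerate}
\item[(a)] For every agent $j$ and $z\ge0$, we have $\P_-(\Gamma_k,\ |Y^j_t|>z)\le CK^{4n}e^{-cz}f_-(t)$.
\item[(b)] If $B\in\mathcal G^j_t$ and $B\subseteq E\in\mathcal H^j_{2k}$, then $\P_-(\Gamma_k\cap B)\le CK^{4n}\,\Q^j(E)^c\,f_-(t)$.
\item[(c)] We have $\P_-(\Gamma_k)\le CK^{4n}e^{-ck^{1/3}}f_-(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G^j:=\{Y^j_s\ge-K\text{ for }k<s\le t\}$. By Lemma~\ref{lem:barrier}, we have $\Gamma_k\subseteq\bigcap_jG^j$. We claim that, for $E\in\mathcal H^j_{2k}$ and $y\ge0$,
\begin{equation}\label{eq:star}
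(1+t)^{3/2}\,\Q^j(E\cap G^j,\ Y^j_t\le y)\le CK^4(1+y)^2\,\Q^j(E)^{1/2}.
\end{equation}
For $t\le4k$, this holds because $K\ge k$. For $t>4k$, we apply Lemma~\ref{lem:ballot}(a) at time $2k$. The left-hand side is then at most
\[
C(1+y+K)^2\,\E_{\Q^j}\big[(1+|Y^j_{2k}|+K)^2;E\big].
\]
Now \eqref{eq:star} follows from the Cauchy--Schwarz inequality and $\E_\Q[Y_{2k}^4]\le Ck^2$.

(a) By \eqref{eq:transfer}, \eqref{eq:plus} and \eqref{eq:star}, every agent $i$ satisfies
\begin{equation}\label{eq:low}
\P_-(\Gamma_k,\ Y^i_t\le-z/n)\le e^D\,\P_+(G^i,\ Y^i_t\le-z/n)\le CK^4e^{-(1-\lambda)z/n}f_-(t).
\end{equation}
Further, we use \eqref{eq:minus} and \eqref{eq:star} on the unit intervals above a level $y\in\R$ and sum. This gives
\[
\P_-(G^i,\ Y^i_t>y)\le CK^4(1+\max(y,0))^2e^{-\lambda y}f_-(t)^{1/n}.
\]
Suppose that $|Y^j_t|>z$ and that $Y^i_t>-z/n$ for all $i$. Then $Y^j_t>z$. Since the walks are independent, this part of $\Gamma_k$ has $\P_-$-probability at most
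\[
\P_-(G^j,\ Y^j_t>z)\prod_{i\ne j}\P_-(G^i,\ Y^i_t>-z/n)\le CK^{4n}(1+z)^2e^{-\lambda z/n}f_-(t).
\]
Together with \eqref{eq:low}, this proves (a).

(b) For $z\ge0$, part (a), \eqref{eq:transfer}, \eqref{eq:plus} and \eqref{eq:star} give
\begin{align*}
\P_-(\Gamma_k\cap B)&\le\P_-(\Gamma_k,\ Y^j_t>z)+e^D\,\P_+(B\cap G^j,\ Y^j_t\le z)\\
&\le CK^{4n}\big(e^{-cz}+e^z\,\Q^j(E)^{1/2}\big)f_-(t).
\end{align*}
We take $z=-\frac14\log\Q^j(E)$, or let $z\to\infty$ if $\Q^j(E)=0$.

(c) For $k=1$, apply (b) with $B$ and $E$ equal to the whole space. If $N=k\ge2$, then all views are $k$-regular and some view is not $(k-1)$-regular. So there are two possibilities. In the first, $k\le t$ and some agent $i$ plays $-$ at time $k$. Some $j\ne i$ observes $i$, and we apply (b) to $B=E=\{a^i_k=-\}$, together with Lemma~\ref{lem:penalty}(a). In the second, $B^j_k$ occurs for some $j$, and we apply (b) together with Lemma~\ref{lem:penalty}(b).
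\end{proof}

Let $\bar U_t$ be the event that every agent plays $-$ at least once after time $t$. We set
\[
u_t:=\P_-(U_t)+\P_+(\bar U_t),\qquad M_t:=\max\Big(2,\ \max_{s\le t}\frac{e_s}{f(s)}\Big).
\]
The following lemma is the self-improving estimate on which Theorem~\ref{thm:order} rests.

\begin{lem}\label{lem:improve}
For all $t\ge1$, we have $u_t\le C(\log M_t)^{4n}f(t)$.
\end{lem}

\begin{proof}
By symmetry, it suffices to bound $\P_-(U_t)$. If $\rho_->\rho$, then \eqref{eq:transfer}, \eqref{eq:minus} and \eqref{eq:plus} give
\[
\P_-(U_t)\le ne^D\,\P_+(W_t\le0)+\P_-(W_t>0)^n\le Ce^{-\rho_-t}\le Cf(t).
\]
If $\rho_-=\rho$, then $f/f_-$ is bounded or non-decreasing. So \eqref{eq:M} holds with $M=CxM_t$, where $x:=f(t)/f_-(t)\ge1$. Summing Lemma~\ref{lem:core}(c) over $k$ yields
\[
\P_-(U_t)\le C\big(\log(CxM_t)\big)^{4n}f(t)/x\le C(\log M_t)^{4n}f(t).\qedhere
\]
\end{proof}

Our last lemma is the only place where \eqref{C2} is used. It says that an agent who has been wrong for a long time rarely stays wrong after seeing a correct action. Let $A^i[s,t]$ be the event that $a^i_r=+$ for all $s\le r\le t$, and let $\bar A^i[s,t]$ be its mirror version.

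\begin{lem}\label{lem:stubborn}
Assume \eqref{C2}. There is $\alpha_1>\rho$ such that, for $j\in\mathcal N_i$ and $1\le m<t$,
\[
\P_-(A^i[t-m,t+1],\ a^j_t=-)\le e^{-\alpha_1m}e_{t-m}+Cme^{-cm}e_t.
\]
\end{lem}

\begin{proof}
By \eqref{C2} and \eqref{eq:KL}, we can choose $\rho<\alpha_1<\alpha_2<\E_+[X]$ such that $p_1:=\mu_+(X>\alpha_2+d_+-d_-)>0$. Let $\Delta:=S^i_t-S^i_{t-m}$. By independence and Markov's inequality,
\[
\P_-(a^i_{t-m}=+,\ \Delta>\alpha_1m)\le e^{-\alpha_1m}e_{t-m}.
\]
By \eqref{eq:bayes} at time $t+1$ and by \eqref{eq:view}, the part of the event with $\Delta\le\alpha_1m$ has probability at most
\[
e^D\sum_v\pi^+_t(v)\,\P_+(\tau^i(v)>t,\ \Delta\le\alpha_1m).
\]
Here $v$ runs over the views of $i$ of length $t$ in which $i$ plays $+$ during $[t-m,t]$ and $j$ plays $-$ at time $t$. We have $\sum_v\pi^+_t(v)\P_+(\tau^i(v)>t)\le\P_+(a^j_t=-)\le e_t$. So it suffices to show that, for each such $v$ and $\tau=\tau^i(v)$,
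\begin{equation}\label{eq:boost}
\P_+(\tau>t,\ \Delta\le\alpha_1m)\le Cme^{-cm}\,\P_+(\tau>t).
\end{equation}
On the event on the left, there is a first $s\in(t-m,t]$ with $X_s\le\alpha_2$. For this $s$, both of the following events occur:
\begin{align*}
F_s&:=\{S_t-S_{s-1}\le\alpha_2(t-s+1)-(\alpha_2-\alpha_1)m\},\\
F'_s&:=\{\tau>s-1\}\cap\{S_r-X_s+\alpha_2\ge b_r(v)+d_-\text{ for }s\le r\le t\}.
\end{align*}
For small $\varepsilon>0$, we have $\E_+[e^{-\varepsilon(X-\alpha_2)}]\le1$, and hence $\P_+(F_s)\le e^{-cm}$. Given the first $s-1$ signals, $F_s$ is decreasing and $F'_s$ is increasing in the independent variables $X_s,\ldots,X_t$. By Harris' inequality \cite{Harris}, such events are negatively correlated. Thus $\P_+(F_s\cap F'_s)\le e^{-cm}\P_+(F'_s)$.

The event $F'_s$ does not involve the $s$-th signal. If it occurs and $X_s>\alpha_2+d_+-d_-$, then $S_r>b_r(v)+d_+$ for $s\le r\le t$, and so $\tau>t$ by \eqref{eq:threshold}. Therefore $p_1\P_+(F'_s)\le\P_+(\tau>t)$. Summing over $s$ gives \eqref{eq:boost}.
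\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

From now on, constants may also depend on the strategy profile.

\subsection{Proof of Theorem~\ref{thm:order}}

We show that $(M_t)$ is bounded, which is the upper bound in \eqref{eq:main}. The lower bound then follows from Theorem~\ref{thm:optimal}, whose proof uses only Lemma~\ref{lem:history}.

Suppose that $M_t\to\infty$. For a non-negative sequence $(x_t)$, write
\[
\|x_t\|:=\limsup_{t\to\infty}\frac{x_t}{M_tf(t)}.
\]
This functional is monotone and subadditive. Since $M_t$ is non-decreasing and $f(t-1)/f(t)\to e^\rho$, it satisfies $\|x_{t-l}\|\le e^{\rho l}\|x_t\|$ for each fixed $l\ge0$. By Lemma~\ref{lem:improve}, we have $\|u_t\|=0$. On the other hand, $e_t=M_tf(t)$ for infinitely many $t$, so $\|e_t\|=1$. We will reach a contradiction by proving that $\|e_t\|=0$.

\medskip
\emph{First case: \eqref{C2} holds.} By Lemma~\ref{lem:stubborn},
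\[
\eta_m:=\max_i\max_{j\in\mathcal N_i}\big\|\P_-(A^i[t-m,t+1],\ a^j_t=-)\big\|\to0,\quad\text{as }m\to\infty.
\]
Fix an agent $i$. The distance of $j$ from $i$ is the length of a shortest chain of observations from $i$ to $j$. It is less than $n$.

We first claim that, if $j$ has distance $g$, then for every $l\ge0$,
\begin{equation}\label{eq:spread1}
\lim_{m\to\infty}\big\|\P_-\big(A^i[t-m,t]\setminus A^j[t-g-l,t-g]\big)\big\|=0.
\end{equation}
This is clear for $g=0$. Let $g\ge1$, and let $j'$ be an agent at distance $g-1$ who observes $j$. Suppose that $A^{j'}[t-g-l-m',t-g+1]$ occurs and that $a^j_s=-$ for some $s\in[t-g-l,t-g]$. Then $A^{j'}[s-m',s+1]\cap\{a^j_s=-\}$ occurs. By the induction hypothesis for $j'$, the upper limit in \eqref{eq:spread1} is therefore at most $(l+1)e^{\rho(g+l)}\eta_{m'}$. Letting $m'\to\infty$ proves the claim.

If every agent plays $+$ at time $t-g$, where $g$ is her distance, then $U_{t-n}$ occurs. Since $\|u_{t-n}\|=0$, we obtain from \eqref{eq:spread1} that $\|\P_-(A^i[t-m,t])\|\to0$ as $m\to\infty$. The mirror version reads
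\begin{equation}\label{eq:longrun}
\lim_{m\to\infty}\big\|\P_+(\bar A^j[t-m,t])\big\|=0\quad\text{for every agent }j.
\end{equation}

Our second claim is that, for every agent $j$,
\begin{equation}\label{eq:spread2}
\lim_{m\to\infty}\big\|\P_-(a^i_t=+,\ \bar A^j[t-m,t])\big\|=0.
\end{equation}
For $j=i$, the event is empty. Otherwise, let $j'$ be as before and let $m>l$. Either $j'$ plays $-$ throughout $[t-l,t]$, or she plays $+$ at some time in this interval. At that time she has observed $\bar A^j[t-m,t-l-1]$. Hence \eqref{eq:bayes} gives
\begin{align*}
\P_-(a^i_t=+,\ \bar A^j[t-m,t])\le{}&\P_-(a^i_t=+,\ \bar A^{j'}[t-l,t])\\
&+(l+1)e^D\,\P_+(\bar A^j[t-m,t-l-1]).
\end{align*}
We apply $\|\cdot\|$, let $m\to\infty$ using \eqref{eq:longrun}, and then let $l\to\infty$. This proves \eqref{eq:spread2} by induction on the distance.

Finally,
\[
\P_-(a^i_t=+)\le u_{t-m-1}+\sum_j\P_-(a^i_t=+,\ \bar A^j[t-m,t]).
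\]
By \eqref{eq:spread2}, we get $\|\P_-(a^i_t=+)\|=0$. Summing over $i$ and adding the mirror version yields $\|e_t\|=0$.

\medskip
\emph{Second case: the network is complete.} Now every view is the whole history. For a history $h$ of length $t$ with positive probability, we set
\[
p_\pm(h):=\P_\pm(H_t=h),\qquad R^j_s:=\log\frac{\P_+(\tau^j(h)>s)}{\P_-(\tau^j(h)>s)}.
\]
The threshold of agent $j$ at time $t$ is $b_t=-\sum_{i\ne j}R^i_{t-1}$. Let $\varepsilon_t:=\sum_h\min(p_+(h),p_-(h))$. Then $\varepsilon_t\le e_t$, as we see by sorting the histories according to $h^1_t$. Further, $e_{t+1}\le C\varepsilon_t$ by \eqref{eq:bayes}.

Call $h$ \emph{split} at time $s$ if both actions are played at that time. The histories that fail to be split at $t-1$ or at $t$ contribute at most $2u_{t-2}$ to $\varepsilon_t$. We fix $J>0$ and divide the other histories into two groups.

The first group consists of those with $|R^j_t-R^j_{t-1}|>J$ for some $j$. By \eqref{eq:product}, passing from $h|_{t-1}$ to $h$ multiplies $p_\pm$ by one conditional probability for each agent. For agent $j$, one of her two factors is at most $e^{-J}$. So $\sqrt{p_+p_-}$ is multiplied by at most $e^{-J/2}$.

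Next, let $h'$ have length $t-2$, and let $B$ be the event that $H_{t-2}=h'$ and that there is a split at $t-1$. On $B$, some agent plays $-$ at time $t-1$. The mirror version of \eqref{eq:bayes} gives $\P_+(B)\le ne^Dp_-(h')$, and clearly $\P_-(B)\le p_-(h')$. The same holds with the states exchanged. By the Cauchy--Schwarz inequality, the sum of $\sqrt{p_+p_-}$ over the split one-step extensions of $h'$ is at most
\[
\sqrt{\P_+(B)\P_-(B)}\le C\min(p_+(h'),p_-(h')).
\]
Each history has $2^n$ one-step extensions, and $\min(p_+,p_-)\le\sqrt{p_+p_-}$. Hence the first group contributes at most $Ce^{-J/2}\varepsilon_{t-2}$, where $C$ does not depend on $J$.

Let $h$ belong to the second group, and set $R:=\sum_jR^j_t$ and $D':=D+nJ$. On $\{\tau^j(h)>t\}$, we have
\[
S^j_t\ge R^j_t-R-D'\ \text{ if }h^j_t=+,\qquad S^j_t\le R^j_t-R+D'\ \text{ if }h^j_t=-.
\]
Since $e^{R^j_t}=\E_-[e^{S^j_t}\mid\tau^j(h)>t]$, the first inequality forces $R\ge-D'$, and the second forces $R\le D'$. Both cases occur, so $|R|\le D'$. Thus $S^j_t\ge R^j_t-2D'$ in the first case and $S^j_t\le R^j_t+2D'$ in the second. Using the first of the following expectations in the first case and the other one in the second, we obtain
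\begin{align*}
\E_-[e^{\lambda S^j_t};\tau^j(h)>t]&=\E_+[e^{-(1-\lambda)S^j_t};\tau^j(h)>t]\\
&\ge e^{-2D'}\,\P_+(\tau^j(h)>t)^\lambda\,\P_-(\tau^j(h)>t)^{1-\lambda}.
\end{align*}
Taking the product over $j$ gives
\[
\min(p_+(h),p_-(h))\le p_+(h)^\lambda p_-(h)^{1-\lambda}\le e^{2nD'}\,\E_-\big[e^{\lambda\sum_jS^j_t};H_t=h\big].
\]
So the second group contributes at most $e^{2nD'}e^{n\Lambda(\lambda)t}$. This is $o(f(t))$, because $-n\Lambda(\lambda)=(1+(n-1)\lambda)\rho_->\rho$.

Altogether, $e_{t+1}\le Cu_{t-2}+Ce^{-J/2}e_{t-2}+o(f(t))$. Hence $\|e_t\|\le Ce^{-J/2}$, and letting $J\to\infty$ yields $\|e_t\|=0$. \qed

\subsection{Proof of Theorem~\ref{thm:optimal}}

By symmetry, we may assume that $f=O(f_-)$. Then \eqref{eq:M} holds for all $t$ with a single constant $M$. As in \cite{Brandl}, we select one history that is eventually always correct in state $+$. Since $(e_t)$ is summable, there is $k$ such that, with $\P_+$-probability at least $1/2$, nobody plays $-$ after time $k$. Hence some infinite history $h$ with no $-$ after time $k$ has $\P_+$-probability at least $2^{-nk-1}$. We apply Lemma~\ref{lem:history} to $h|_t$, with $nk+1$ in place of $k$. By \eqref{eq:product}, for $t>k$,
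\begin{equation}\label{eq:lower}
\P_-(a^i_t=+\text{ for all }i)\ge\prod_i\P_-(\tau^i(h|_t)>t)\ge cf_-(t)\ge cf(t).
\end{equation}
This is the first inequality in \eqref{eq:main}. \qed

\subsection{Proof of Theorem~\ref{thm:conditioned}}

Since $f=O(f_-)$, we have $\rho_-=\rho$ and $\kappa_-=\kappa$. The quantity inside the absolute value in the theorem is therefore $Y^j_t$. By Theorem~\ref{thm:order}, the bound \eqref{eq:M} holds for all $t$ with a single $M$, so $K\le Ck$ in Lemma~\ref{lem:core}. The conditioning event is contained in $U_t=\bigcup_k\Gamma_k$, and by \eqref{eq:lower} it has probability at least $cf_-(t)$ for large $t$. Parts (a) and (c) of Lemma~\ref{lem:core} give
\[
\P^*_t(|Y^j_t|>z)\le C\sum_{k\ge1}k^{4n}\min\big(e^{-cz},e^{-ck^{1/3}}\big)\le Ce^{-cz/2},
\]
where we bounded the minimum by the geometric mean.

If $T_t=s\ge1$, then $N\ge s$ and some agent $i$ plays $-$ at time $s$. We apply Lemma~\ref{lem:core}(b) to $B=E=\{a^i_s=-\}$ and to an agent $j\ne i$ who observes $i$. With Lemma~\ref{lem:penalty}(a) and Lemma~\ref{lem:core}(c), this yields
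\[
\P^*_t(T_t=s)\le C\sum_{k\ge s}k^{4n}\min\big(e^{-cs},e^{-ck^{1/3}}\big)\le Ce^{-cs/2}.
\]
Summing over $s>z$ completes the proof. \qed

\end{document}
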